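\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\newcounter{st}
\newcommand{\st}[1]{\refstepcounter{st}\medskip\noindent\textbf{#1 \thest.} }
\newcommand{\pf}[1]{\medskip\noindent\textit{#1.} }
\newcommand{\sect}[1]{\begin{center}\textsc{#1}\end{center}}
\def\qed{\hfill$\square$}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\<{\langle}\def\>{\rangle}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}{\Large\textbf{Note on Dvoretzky's theorem for polynomials}}

\bigskip\textbf{Abstract}

\medskip\begin{minipage}{.78\textwidth}
A polynomial is round on a subspace if it is constant on the unit sphere of
that subspace. Dol'nikov and Karasev [DK] proved the conjecture of Gromov and
Milman that every form of even degree $d$ in at least $n(d,k)$ variables is
round on some $k$-dimensional subspace, but their proof gives no bound on
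$n(d,k)$. First, we prove that $n(d,k)$ grows polynomially in $k$ for every $d$.
Second, we show that $n(4,k)$ has order exactly $k^3$. This proves for
quartics the upper bound $O(k^d)$ conjectured by Milman [Mi], which remains open
for even $d\ge6$. Finally, we show that any $s$ Hermitian matrices of size
$n>(s+1)k$ compress to scalars on a common $k$-dimensional subspace.
This gains a factor of order $s$ over the bound of Knill, Laflamme, and
Viola [KLV] for quantum codes, and is within one of the optimal $k$.
\end{minipage}

\bigskip\textsc{1. Introduction}
\end{center}

\st{Definition} A \textbf{form} is a real homogeneous polynomial. A form $f$ of
degree $d$ on a Euclidean space is \textbf{round} on a subspace $L$ if
$f(x)=c\|x\|^d$ for all $x\in L$ and some constant $c$. For odd $d$ this means
that $f$ vanishes on $L$.

Let $n(d,k,s)$ be the least $n$ such that any $s$ forms of degree $d$ on $\R^n$
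are round on a common $k$-dimensional subspace, and let $n(d,k):=n(d,k,1)$.
We always take $k\ge2$.

\medskip Dvoretzky's theorem finds nearly Euclidean sections of a convex body.
Gromov and Milman conjectured that for polynomials one can find exactly
Euclidean sections, that is, $n(d,k)<\infty$ for even $d$. Milman also
conjectured that $n(d,k)$ is of order $k^d$; see [Mi] and [DK, Section 1].
Counting parameters (Proposition \ref{count}) gives a lower bound of order
$k^{d-1}$.

For quadratic forms, $n(2,k)=2k-1$. The case $k=2$ is due to Gromov, Milman,
and Makeev [Mi, Ma], and the form $\sum_ix_i^d$ can be treated by
averaging [Mi]. For odd $d$, finiteness is a theorem of Birch [Bi], and
$n(d,k)\le k+\binom{k+d-1}d$ by [DK].

Dol'nikov and Karasev proved finiteness for all even $d$ [DK]. They use a
Borsuk--Ulam theorem for non-abelian 2-groups that rests on Carlsson's solution
of the Segal conjecture and comes with no estimate. They left the problem of
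bounding $n(d,k)$ open, even for $d=4$, and pointed to conjectures in [Ba] that
would make their topological step polynomial. To our knowledge no explicit bound
has been found since. Klartag and Moshe recently proved that the dimension in
Dvoretzky's theorem is polynomial in $1/\varepsilon$ [KM]. That dimension tends
to infinity as $\varepsilon\to0$, so it does not produce exact sections.

In Section 2 we obtain a polynomial bound in every degree.

\st{Theorem}\label{poly} For every even $d\ge4$,
\[ n(d,k,s)\le(sk)^{E},\qquad\text{where }E=d^{\,4+\log_2d}. \]

The starting point is an idea from Chen's work on Lebesgue's universal cover
problem [Ch, Thm.~4]. He distributes a system of equations on $O(n)$ among the
sign changes of the columns, in such a way that its Euler class is the top class
of the real flag manifold. Applied to the coefficients of a form, this removes
every monomial that has an odd exponent. We then symmetrize the remaining
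coefficients in $\lfloor\log_2d\rfloor$ further rounds. The iterated wreath
products that appear, and their combination with Milman's averaging, are taken
from [DK]. The new points are that logarithmically many rounds are enough, and
that each round needs only the Euler class of an abelian group, which is
effective.

In Section 3 we use a different argument, which is stronger in small degrees.

\st{Theorem}\label{quartic} (i) For quartic forms,
\[ k+\frac1k\left(\binom{k+3}4-1\right)\le n(4,k)\le2k+\binom{2k+1}3. \]
The two sides are asymptotic to $\frac1{24}k^3$ and $\frac43k^3$.
\\(ii) For every even $d$, $n(d,k)=O_d(k^{1\cdot3\cdot5\cdots(d-1)})$.

\medskip Thus Milman's upper bound holds for $d=4$, and the true exponent there
is 3. For even $d\ge6$ we do not reach his exponent. Theorem \ref{quartic}(ii)
gives 15 for $d=6$, and Theorem \ref{poly} is the better bound for large $d$.

\st{Corollary}\label{lp} For every even integer $p>0$ there is $\alpha>0$ such
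that every $n$-dimensional subspace of real $L_p$ contains a subspace of
dimension $\lfloor n^\alpha\rfloor$ that is isometric to a Euclidean space.
For $p=4$, the largest dimension that can be guaranteed is of order $n^{1/3}$.

\medskip The case of several forms of degree 2 has been studied in quantum
information theory. A subspace of $\C^n$ on which given Hermitian matrices
$A_1,\ldots,A_s$ compress to scalars is a quantum code detecting these errors.
Knill, Laflamme, and Viola used Tverberg's theorem to find a code of dimension
about $n/s^2$ [KLV]. In the version of Li and Poon, a $k$-dimensional code exists
if $n\ge(s+1)^2(k-1)$ [LP]. For $s=2$ the exact condition is $n\ge3k-2$ [LPS].
For general $s$, the known examples only rule out dimensions above about $n/s$,
and this gap is part of Weaver's quantum Tur\'an problem [W].
We determine the optimal dimension to within one.

\st{Theorem}\label{herm} (i) If $n>(s+1)k$, then for any Hermitian $n\times n$
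matrices $A_1,\ldots,A_s$ there is an isometry $W:\C^k\to\C^n$ such that every
$W^*A_iW$ is a scalar matrix. The same holds over $\R$, so
$n(2,k,s)\le(s+1)k+1$.
\\(ii) Over either field, this fails for some $A_1,\ldots,A_s$ whenever
$n\le(s+1)(k-1)$.

\sect{2. A Polynomial Bound in Every Degree}

Cohomology is taken with coefficients in $\F_2$. Let $\Gamma$ be an elementary
abelian 2-group. Then $H^*(B\Gamma)$ is a polynomial ring whose linear forms are
the characters of $\Gamma$. A real representation $V$ of $\Gamma$ is a sum of
characters, and its Euler class $e(V)$ is their product. We use the standard
fact that if $\Gamma$ acts freely on a compact polyhedron $X$ and the image of
$e(V)$ in $H^*(X/\Gamma)$ is nonzero, then every continuous equivariant map
$X\to V$ has a zero.

\st{Lemma}\label{signs} Let $f_1,\ldots,f_s$ be forms of degree $d$ on $\R^n$,
where $n\ge m+s\binom{m+d-2}{d-1}$. Then there is an isometry $W:\R^m\to\R^n$
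such that every $f_i\circ W$ is even in each of its $m$ variables.

\pf{Proof} Let $\Gamma=\{\pm1\}^n$ act on $O(n)$ by changing the signs of the
columns $v_1,\ldots,v_n$, and let $w_j$ be its $j$th coordinate character.
Borel [Bo] showed that
\[ H^*(O(n)/\Gamma)=\F_2[w_1,\ldots,w_n]/(\sigma_1,\ldots,\sigma_n), \]
where the $\sigma_i$ are the elementary symmetric polynomials.

For a homogeneous integer polynomial $p$ of degree $\binom n2$, write
\[ \sum_{\pi\in S_n}\mathrm{sgn}(\pi)\,\pi p=I(p)\prod_{i<j}(w_j-w_i),
\qquad I(p)\in\Z. \]
A monomial has $I=\pm1$ if its exponents are a permutation of $0,1,\ldots,n-1$.
Otherwise two of its exponents are equal and $I=0$. Also $I(\sigma_ip')=0$,
because an alternating polynomial of degree less than $\binom n2$ is zero.
So $I\bmod2$ is well defined on the top degree of $H^*(O(n)/\Gamma)$.

Expand each $f_i(\sum_{j>n-m}y_jv_j)$ in the variables $y_j$. The coefficient of
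$y^\alpha$ is a function on $O(n)$ that transforms by the character
$\sum_j\alpha_jw_j$. The coefficients for which some $\alpha_j$ is odd form an
equivariant map $O(n)\to V$, and we need a zero of this map.

Order monomials lexicographically with $w_1>\cdots>w_n$. The leading monomial of
$e(V)$ is $\prod_jw_j^{b_j}$, where $b_j$ counts the pairs $(i,\alpha)$ for which
$j$ is the first index with $\alpha_j$ odd. For $j\le n-m$ we have $b_j=0$.
For $j>n-m$, each such $y^\alpha$ is divisible by $y_j$, so
\[ b_j\le s\binom{m+d-2}{d-1}\le n-m\le j-1. \]
Hence $e(V)\prod_jw_j^{j-1-b_j}$ is a polynomial with leading monomial
$\prod_jw_j^{j-1}$. This is the smallest monomial whose exponents are a
permutation of $0,\ldots,n-1$, so all other terms have $I=0$. The product is
therefore the top class, and $e(V)\ne0$ in $H^*(O(n)/\Gamma)$.\qed

\st{Remark} For odd $d$, Lemma \ref{signs} gives
$n(d,k)\le k+\binom{k+d-2}{d-1}$, which has the optimal order $k^{d-1}$.
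We claim no novelty here. Real linear spaces on hypersurfaces of odd degree were
also studied by Debarre and Manivel [DM].

\medskip For the rest of this section, fix $k$, $s$, and $d=2r\ge4$. Let $q$ be
the least power of 2 with $q\ge4sk^{4d}$, and let $T$ be the elementary abelian
group of order $q$, written additively. By Proposition \ref{design}, there are
rotations $R_t\in SO(k)$, $t\in T$, such that
\begin{equation}\label{avg}
\sum_{t\in T}p(R_tx)\text{ is round on $\R^k$ for every form $p$ of even degree
at most $d$.}
\end{equation}

\st{Definition} We define Euclidean spaces $E_j$, finite groups
$G_j\subset O(E_j)$, and linear maps $\iota_j:\R^k\to E_j$. Let $E_1=\R$,
$G_1=\{\pm1\}$, and $\iota_1(x)=x_1$. Then let
\[ E_{j+1}=\bigoplus_{t\in T}E_j,\qquad G_{j+1}=G_j^T\rtimes T,\qquad
\iota_{j+1}(x)=(\iota_j(R_tx))_{t\in T}, \]
where $G_j^T$ acts on each summand separately and $T$ permutes the summands by
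translation.

\medskip Thus $\dim E_j=q^{j-1}$, and $G_j$ contains all sign changes of the
coordinates. In particular, all nonzero $G_j$-invariant forms have even degree.
Each step of the construction doubles the degree up to which invariant forms
become round.

\st{Lemma}\label{tree} If $p$ is a $G_j$-invariant form on $E_j$ with
$\deg p\le d$ and $\deg p<2^j$, then $p\circ\iota_j$ is round on $\R^k$.

\pf{Proof} For $j=1$, $p$ is constant. Assume the lemma for $j$, and let $p$ be
a $G_{j+1}$-invariant form with $\deg p\le d$ and $\deg p<2^{j+1}$. Average each
monomial of $p$ over $G_j^T$ and then over $T$. This shows that $p$ is a linear
combination of forms
\[ \sum_{\tau\in T}\prod_{t\in T}p_t(z_{t+\tau}),\qquad z_t\in E_j, \]
where the $p_t$ are $G_j$-invariant forms whose degrees sum to $\deg p$.

Consider one such form, and let $p_u$ have the largest degree among the $p_t$.
For $t\ne u$ we have $\deg p_t<2^j$, so by induction
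$p_t(\iota_j(R_{t+\tau}x))=c_t\|x\|^{\deg p_t}$, with $c_t$ independent of
$\tau$. Substituting $z=\iota_{j+1}(x)$ therefore gives
\[ \Big(\prod_{t\ne u}c_t\Big)\|x\|^{\deg p-\deg p_u}
\sum_{\tau\in T}(p_u\circ\iota_j)(R_\tau x), \]
which is round by (\ref{avg}).\qed

\medskip It remains to make the given forms $G_j$-invariant, and we do this one
value of $j$ at a time. The configuration space below is a product of the joins
used for the topological Tverberg theorem [V].

\st{Lemma}\label{step} Let $j,m\ge1$, $D=mq^j$, and $N=sD^r+D$. Suppose that
$f_1,\ldots,f_s$ are $G_j^{mN}$-invariant forms of degree $d$ on $E_j^{mN}$.
Then there is an isometry $L:E_{j+1}^m\to E_j^{mN}$ such that every $f_i\circ L$
is $G_{j+1}^m$-invariant.

\pf{Proof} The space $E_{j+1}^m$ has dimension $D$. Write its points as
$z=(z_{a,t})$, with $1\le a\le m$, $t\in T$, and $z_{a,t}\in E_j$. The group
$G_{j+1}^m$ is generated by $G_j^{mq}$ and $\Gamma=T^m$, where
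$(\tau z)_{a,t}=z_{a,t+\tau_a}$ for $\tau\in\Gamma$. Index the summands of
$E_j^{mN}$ by pairs $(a,l)$, with $1\le a\le m$ and $1\le l\le N$.

Let $X$ be the product of $m$ copies of the $N$-fold join $T*\cdots*T$.
The $a$th component of a point $\xi\in X$ consists of weights
$\lambda_{a,l}\ge0$ with $\sum_l\lambda_{a,l}=1$ and labels $t_{a,l}\in T$, where
a label is forgotten when its weight is 0. The space $X$ is $(N-2)$-connected,
and $\tau\in\Gamma$ acts on it by adding $\tau_a$ to every label $t_{a,l}$.
This action is free. Define linear maps
\[ L_\xi:E_{j+1}^m\to E_j^{mN},\qquad
(L_\xi z)_{a,l}=\sqrt{\lambda_{a,l}}\;z_{a,t_{a,l}}. \]
They depend continuously on $\xi$, and $L_{\tau\xi}=L_\xi\circ\tau$.

For $g=(g_{a,t})\in G_j^{mq}$ we have $L_\xi\circ g=g'\circ L_\xi$, where
$g'_{a,l}=g_{a,t_{a,l}}$. So $f_i\circ L_\xi$ is $G_j^{mq}$-invariant for every
$\xi$. In particular, it is a form of degree $r$ in the squares of the $D$
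coordinates. Also
\[ \|L_\xi z\|^2=\sum_{a,t}\mu_{a,t}\|z_{a,t}\|^2,\qquad
\text{where }\mu_{a,t}=\sum_{l:\,t_{a,l}=t}\lambda_{a,l}. \]

Let $U$ be the space of tuples consisting of $s$ forms of degree $d$ and one
quadratic form on $E_{j+1}^m$, all even in every coordinate. Then
$\dim U\le sD^r+D=N$. The representation $V=U/U^\Gamma$ contains no trivial
character, so $e(V)\ne0$ in $H^*(B\Gamma)$. Moreover $\dim V\le N-1$, as
$U^\Gamma\ne0$. By the connectivity of $X$, the map
$H^i(B\Gamma)\to H^i(X/\Gamma)$ is injective for $i\le N-1$. Hence the
equivariant map
\[ X\to V,\qquad\xi\mapsto(f_1\circ L_\xi,\ldots,f_s\circ L_\xi,
\|L_\xi(\cdot)\|^2)+U^\Gamma, \]
has a zero $\xi$. For this $\xi$, each $f_i\circ L_\xi$ is $\Gamma$-invariant,
and so $G_{j+1}^m$-invariant. Also $\mu_{a,t}$ does not depend on $t$, so it
equals $1/q$. Take $L=\sqrt q\,L_\xi$.\qed

\pf{Proof of Theorem \ref{poly}} Let $\ell=\lfloor\log_2d\rfloor$ and
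$m_{\ell+1}=1$. For $j=\ell,\ldots,1$, let $m_j=mN$ be the number given by
Lemma \ref{step} for $m=m_{j+1}$. Let $f_1,\ldots,f_s$ be forms of degree $d$ on
$\R^n$, where $n=m_1+s\binom{m_1+d-2}{d-1}$.

Lemma \ref{signs} gives an isometry $E_1^{m_1}\to\R^n$ that pulls the forms back
to $G_1^{m_1}$-invariant forms. Applying Lemma \ref{step} for $j=1,\ldots,\ell$
and composing, we obtain an isometry $L:E_{\ell+1}\to\R^n$ such that every
$f_i\circ L$ is $G_{\ell+1}$-invariant. Since $d<2^{\ell+1}$, Lemma \ref{tree}
shows that every $f_i\circ L\circ\iota_{\ell+1}$ is round. The same lemma applies
to the invariant form $\|z\|^2$, so the nonzero map $\iota_{\ell+1}$ is a
multiple of an isometry. The image of $L\circ\iota_{\ell+1}$ is thus a
$k$-dimensional subspace on which all $f_i$ are round.

To estimate $n$, let $D_j=m_jq^{j-1}$. Then $D_{\ell+1}=q^\ell$ and
$D_j=D_{j+1}(sD_{j+1}^r+D_{j+1})/q$. As $q\ge s+1$, we get
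$D_{j+1}\le D_j\le D_{j+1}^{r+1}$, so $q\le m_1=D_1\le q^{\ell(r+1)^\ell}$.
Also $n\le(s+1)m_1^{d-1}\le m_1^d$ and $q<8sk^{4d}\le(sk)^{4d+3}$. Therefore
\[ n\le(sk)^{(4d+3)\,\ell\,d\,(r+1)^\ell}. \]
For $d\ge4$ we have $(4d+3)\ell\le d^3$ and $(r+1)^\ell\le d^{\log_2d}$, so the
exponent is at most $E$.\qed

\sect{3. Sharp Bounds in Degrees 2 and 4}

Let $P_d$ be the space of forms of degree $d$ on $\R^k$, with the inner product
of $L^2(S^{k-1})$. The orthogonal complement of $\|x\|^2P_{d-2}$ in $P_d$ is the
space $H_d$ of spherical harmonics. The next lemma removes the $H_d$-component
of a form. Its proof minimizes the error and then lowers it using a spare
vector, in the manner of Roudneff's proof of Tverberg's theorem [R].

\st{Lemma}\label{top} Let $f_1,\ldots,f_s$ be forms of degree $d\ge2$ on $\R^n$,
where $n>k+s\binom{k+d-2}{d-1}$. Then there is an isometry $W:\R^k\to\R^n$ such
that every $f_i\circ W$ is divisible by $\|x\|^2$.

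\pf{Proof} Let $h_i(W)$ be the orthogonal projection of $f_i\circ W$ to $H_d$.
By compactness, we may choose an isometry $W$ that minimizes
$\Phi(W)=\sum_i\|h_i(W)\|^2$. We must show that $\Phi(W)=0$.

For $u\in\R^n$, the function $(\partial_uf_i)\circ W$ is a form of degree $d-1$
on $\R^k$ that depends linearly on $u$. So the conditions
\[ u\perp W(\R^k),\qquad(\partial_uf_i)\circ W=0\quad(1\le i\le s) \]
are $k+s\binom{k+d-2}{d-1}$ linear equations, and some unit vector $u$ satisfies
them. For $1\le a\le k$, turn the $a$th column of $W$ towards $u$:
\[ W_{a,t}\,x=Wx+x_a\big((\cos t-1)We_a+(\sin t)u\big). \]
These maps are isometries. Write $p_i=f_i\circ W$ and
$g_i=(\partial_u^2f_i)\circ W$. By the choice of $u$, the Taylor expansion in $t$
has no linear term, and
\[ f_i\circ W_{a,t}=p_i+\frac{t^2}2\big(x_a^2g_i-x_a\partial_ap_i\big)+O(t^3). \]
By Euler's identity,
$\sum_a(x_a^2g_i-x_a\partial_ap_i)=\|x\|^2g_i-d\,p_i$. The projection of this
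form to $H_d$ is $-d\,h_i(W)$. Hence
\[ \sum_{a=1}^k\Phi(W_{a,t})=k\,\Phi(W)-d\,t^2\,\Phi(W)+O(t^3). \]
The left side is at least $k\,\Phi(W)$ for all $t$, so $\Phi(W)=0$.\qed

\pf{Proof of Theorem \ref{quartic}} We first recall why $n(2,k)\le2k-1$. Let a
quadratic form on $\R^{2k-1}$ have orthonormal eigenvectors
$e_1,\ldots,e_{2k-1}$ with eigenvalues $\lambda_1\le\cdots\le\lambda_{2k-1}$.
For each $i<k$, it takes the value $\lambda_k$ at some unit vector in the plane
of $e_i$ and $e_{2k-i}$. It is round on the span of these $k-1$ vectors and
$e_k$.

Now let $d\ge4$ be even and $K\ge n(d-2,k)$. By Lemma \ref{top}, a form of degree
$d$ in more than $K+\binom{K+d-2}{d-1}$ variables restricts to $\|x\|^2g(x)$ on
some $K$-dimensional subspace. The form $g$ has degree $d-2$, so it is round on a
$k$-dimensional subspace of that one. Thus
\[ n(d,k)\le K+1+\binom{K+d-2}{d-1}. \]
Taking $d=4$ and $K=2k-1$ gives the upper bound in (i), and induction on $d$
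gives (ii). The lower bound in (i) is Proposition \ref{count}.\qed

\st{Remark} The proof of Lemma \ref{top} does not extend to the harmonic
components of degree below $d$, because we have no control over the contribution
of $\|x\|^2g_i$ to them. This is why we pass to a new subspace for each degree,
and why the exponents multiply in Theorem \ref{quartic}(ii).

\pf{Proof of Corollary \ref{lp}} Identify the given subspace with $\R^n$. Then
$\|x\|_p^p$ is a form of degree $p$, and the norm is Euclidean on any subspace
where this form is round. So Theorem \ref{quartic} gives the existence
statements.

For sharpness when $p=4$, note that finite sums of fourth powers of linear forms
make up a convex cone that spans the space of quartics on $\R^n$. This cone has
nonempty interior, and each interior point is the fourth power of the norm of an
$n$-dimensional subspace of $L_4$. Let $k(n-k)<\binom{k+3}4-1$. By Proposition
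\ref{count}, some interior point $f$ is round on no $k$-dimensional subspace.
If the corresponding norm were Euclidean on a subspace of dimension $2k-1$, then
$f$ would be the square of a quadratic form there. It would then be round on a
$k$-dimensional subspace, a contradiction. The inequality on $k$ holds for some
$k=O(n^{1/3})$.\qed

\pf{Proof of Theorem \ref{herm}} (i) The real case is Lemma \ref{top} with $d=2$.
In the complex case, let $B_i=W^*A_iW$, and let $B_i^0$ be its traceless part.
Choose an isometry $W$ that minimizes $\Phi(W)=\sum_i\mathrm{tr}\,(B_i^0)^2$.
The columns of $W,A_1W,\ldots,A_sW$ are $(s+1)k<n$ vectors, so some unit vector
$u$ is orthogonal to all of them. Let $Q_a=e_ae_a^*$ for $1\le a\le k$, and
consider the isometries
\[ W_{a,t}=W+(\cos t-1)WQ_a+(\sin t)\,ue_a^*. \]
Since $W^*A_iu=0$,
\[ W_{a,t}^*A_iW_{a,t}=B_i+t^2\Big((u^*A_iu)Q_a-\tfrac12(Q_aB_i+B_iQ_a)\Big)
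+O(t^4). \]
The coefficients of $t^2$ sum over $a$ to $(u^*A_iu)I-B_i$, whose traceless part
is $-B_i^0$. Hence $\sum_a\Phi(W_{a,t})=k\,\Phi(W)-2t^2\Phi(W)+O(t^4)$, and
minimality forces $\Phi(W)=0$.

(ii) Split the space into $s+1$ orthogonal subspaces of dimension less than $k$,
and let $A_0,\ldots,A_s$ be the orthogonal projections to them. If $W^*A_iW$ is
scalar for $1\le i\le s$, then it is also scalar for $i=0$, because
$\sum_iA_i=I$. These $k\times k$ matrices have rank less than $k$, so they all
vanish. But their sum is the identity.\qed

\sect{Appendix A. Two Known Results}

To keep the note self-contained, we include proofs of the two known facts used
above. The first is the usual parameter count, compare [DK, Section 1].

\st{Proposition}\label{count} If $n\ge k$ and
$k(n-k)<\binom{k+d-1}d-1$, then almost every form of degree $d$ on $\R^n$ is
round on no $k$-dimensional subspace.

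\pf{Proof} The pairs $(L,f)$ with $f$ round on $L$ form a vector bundle over the
Grassmannian of $k$-dimensional subspaces, which has dimension $k(n-k)$. Each
fiber has codimension at least $\binom{k+d-1}d-1$ in the space of all forms.
So the total space has smaller dimension than the space of forms, and its image
there has measure zero.\qed

\medskip The second is a weak form of Kane's theorem on designs with equal
weights [K], and the proof is a version of his.

\st{Proposition}\label{design} Let $d\ge2$ be even and $q\ge4k^{4d}$. There are
$R_1,\ldots,R_q\in SO(k)$ such that $\sum_tp(R_tx)$ is round on $\R^k$ for every
form $p$ of even degree at most $d$.

\pf{Proof} Multiplying by a power of $\|x\|^2$ and subtracting a multiple of
$\|x\|^d$, we may assume that $p\in P_d$ has mean zero on the sphere. Let $H$ be
the span of the functions $R\mapsto p(Rx)$ on $SO(k)$, over all such $p$ and all
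$x\in\R^k$. These are matrix coefficients of the action on $P_d$, so
$M:=\dim H\le k^{2d}$. The space $H$ is invariant under left translations, and
its elements have mean zero for the Haar probability measure. Give $H$ the $L^2$
inner product, and define $\delta_R\in H$ by $\<\delta_R,\phi\>=\phi(R)$.
We need $\sum_t\delta_{R_t}=0$.

By invariance, $\|\delta_R\|^2$ is constant, and its integral is $M$. So every
unit vector $\phi\in H$ satisfies $|\phi|\le\sqrt M$. It also satisfies
$\max\phi\ge1/\sqrt M$, because
\[ 0\le\int(\max\phi-\phi)(\phi+\sqrt M)=\sqrt M\max\phi-1. \]

Triangulate the unit sphere of $H$ with simplices of diameter less than $1/(2M)$.
Let $\phi_1,\ldots,\phi_J$ be the vertices and $\lambda_i(\phi)$ the barycentric
coordinates. Choose a path $\gamma:[1,J]\to SO(k)$ with
$\phi_i(\gamma(i))\ge1/\sqrt M$ for all $i$. Then
$\phi(\gamma(i))\ge1/(2\sqrt M)$ whenever $\lambda_i(\phi)>0$.

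Cut $[0,1]$ into consecutive intervals of lengths
$\lambda_1(\phi),\ldots,\lambda_J(\phi)$, and let $g_\phi$ be the function equal
to $i$ on the $i$th interval. Let $\theta_t(\phi)\in[1,J]$ be the mean of
$g_\phi$ on $[\frac{t-1}q,\frac tq]$. It depends continuously on $\phi$. Since
$g_\phi$ has fewer than $M$ jumps, for all but at most $M$ values of $t$ the
number $\theta_t(\phi)$ is an integer $i$ with $\lambda_i(\phi)>0$. Therefore
$F(\phi):=\sum_t\delta_{\gamma(\theta_t(\phi))}$ satisfies
\[ \<F(\phi),\phi\>\ge\frac{q-M}{2\sqrt M}-M\sqrt M>0, \]
as $q\ge4M^2$. Extend each $\theta_t$ to a continuous map from the unit ball of
$H$ to $[1,J]$. By Brouwer's theorem, $F$ vanishes at some $\phi$ in the ball,
and we take $R_t=\gamma(\theta_t(\phi))$.\qed

\sect{References}
\begingroup\parindent=0pt\everypar{\hangindent=2em}

[Ba] T.\ Bartsch (1993), \textsl{Topological Methods for Variational Problems
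with Symmetries}, Lecture Notes in Math.\ \textbf{1560}.

[Bi] B.\ J.\ Birch (1957), Homogeneous forms of odd degree in a large number of
variables, \textsl{Mathematika} \textbf4, 102--105.

[Bo] A.\ Borel (1953), La cohomologie mod 2 de certains espaces homog\`enes,
\textsl{Comment.\ Math.\ Helv.} \textbf{27}, 165--197.

[Ch] Y.\ Chen (2026), Note on Lebesgue's universal cover problem,
arXiv:2607.27227.

[DK] V.\ L.\ Dol'nikov and R.\ N.\ Karasev (2011), Dvoretzky type theorems for
multivariate polynomials and sections of convex bodies,
\textsl{Geom.\ Funct.\ Anal.} \textbf{21}, 301--318; arXiv:1009.0392.

[DM] O.\ Debarre and L.\ Manivel (2000), Sur les intersections compl\`etes
r\'eelles, \textsl{C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ I} \textbf{331}, 887--892.

[K] D.\ M.\ Kane (2015), Small designs for path-connected spaces and
path-connected homogeneous spaces, \textsl{Trans.\ Amer.\ Math.\ Soc.}
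\textbf{367}, 6387--6414.

[KLV] E.\ Knill, R.\ Laflamme, and L.\ Viola (2000), Theory of quantum error
correction for general noise, \textsl{Phys.\ Rev.\ Lett.} \textbf{84},
2525--2528.

[KM] B.\ Klartag and S.\ Moshe (2026), A polynomial bound in Dvoretzky's theorem,
arXiv:2610.03204.

[LP] C.-K.\ Li and Y.-T.\ Poon (2011), Generalized numerical ranges and quantum
error correction, \textsl{J.\ Operator Theory} \textbf{66}, 335--351.

[LPS] C.-K.\ Li, Y.-T.\ Poon, and N.-S.\ Sze (2009), Condition for the higher
rank numerical range to be non-empty, \textsl{Linear Multilinear Algebra}
\textbf{57}, 365--368.

[Ma] V.\ V.\ Makeev (1990), The Knaster problem and almost spherical sections,
\textsl{Math.\ USSR-Sb.} \textbf{66}, 431--438.

[Mi] V.\ D.\ Milman (1988), A few observations on the connections between local
theory and some other fields, in \textsl{Geometric Aspects of Functional
Analysis}, Lecture Notes in Math.\ \textbf{1317}, 283--289.

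[R] J.-P.\ Roudneff (2001), Partitions of points into simplices with
$k$-dimensional intersection. Part I: The conic Tverberg's theorem,
\textsl{European J.\ Combin.} \textbf{22}, 733--743.

[V] A.\ Yu.\ Volovikov (1996), On a topological generalization of the Tverberg
theorem, \textsl{Math.\ Notes} \textbf{59}, 324--326.

[W] N.\ Weaver (2019), The ``quantum'' Tur\'an problem for operator systems,
\textsl{Pacific J.\ Math.} \textbf{301}, 335--349.

\endgroup
\end{document}
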